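# Anomalous energy transport in the Hamiltonian FPU-β chain with vector displacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the FPU-β chain whose atoms move in the plane or in space has infinite Green–Kubo thermal conductivity. The dynamics is purely Hamiltonian: we use no noise, no kinetic approximation and no ergodic hypothesis. The state is the canonical Gibbs state at zero tension, and the temperature and anharmonicity are arbitrary. The result extends to a large class of rotation invariant chains. We also derive the wave equation for the equilibrium fluctuations of momentum and stretch, for these chains and for two-dimensional crystals. Both results follow from the conservation of angular momentum, through a multiscale argument of Mermin–Wagner type. The chain with scalar displacements is not covered.

## 1 Introduction

This paper concerns heat conduction in a chain of atoms that obey Newton's equations. The atom $x\in\mathbb Z$ has position $q_x\in\mathbb R^n$ and momentum $p_x\in\mathbb R^n$. Our main example is the FPU-β Hamiltonian

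$$
H=\sum_x\Big[\tfrac12|p_x|^2+V(q_{x+1}-q_x)\Big],\qquad V(r)=\tfrac12|r|^2+\tfrac\beta4|r|^4 . \tag{1.1}
$$

If Fourier's law holds at temperature $T$, linear response theory gives its coefficient as the Green–Kubo integral

$$
\kappa=\frac1{T^2}\int_0^\infty \mathcal C(t)\,dt, \tag{1.2}
$$

where $\mathcal C$ is the equilibrium autocorrelation of the total energy current, per site. Since the simulations of Lepri, Livi and Politi [14], the conductivity of such chains has been expected to be infinite; see [4, 15] for reviews. Apart from integrable models, we know of no published proof of this for a deterministic chain.

Mellet and Merino-Aceituno [18] approached the question, for $n=1$, through the linearized phonon Boltzmann equation. Building on the work of Lukkarinen and Spohn [17], they derived from it a heat equation with $(-\Delta)^{4/5}$ in place of $-\Delta$. They also stressed that the weak coupling limit leading to the kinetic equation need not preserve the large scale behavior of the chain. The kinetic theory has since been developed further [9, 19], but its derivation from (1.1) reaches only times much shorter than the kinetic time [25]. Here we work with the Hamiltonian dynamics itself.

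Our main result (Theorem 4.1) is the following. Let $n\ge2$, let $\beta\ge0$ and $T>0$ be arbitrary, and start the chain in the Gibbs state proportional to $e^{-H/T}$. Then, for some $\kappa_0>0$ and all small $\lambda>0$,

$$
\frac1{T^2}\int_0^\infty e^{-\lambda t}\,\mathcal C(t)\,dt\ \ge\ \kappa_0\sqrt{\log(1/\lambda)} . \tag{1.3}
$$

Thus (1.2) diverges. The same holds for non-convex springs and for bounded many-body interactions of finite range, such as bending and torsion energies.

We also prove that sound propagates (Theorem 4.2). On the hyperbolic scale, the equilibrium fluctuations of the momentum $p$ and the stretch $r$ solve

$$
\partial_t r=\nabla p,\qquad \partial_t p=c^2\operatorname{div} r . \tag{1.4}
$$

This second result holds on $\mathbb Z^2$ as well as on $\mathbb Z$.

The rate in (1.3) is not expected to be sharp. For the scalar FPU-β chain, kinetic theory predicts $\lambda^{-2/5}$ [17] and nonlinear fluctuating hydrodynamics predicts $\lambda^{-1/2}$ [24]. Chains with transverse motion have been studied numerically and by mode coupling in [1, 26].

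Rigorous divergence results are known for dynamics with a conservative noise, in the harmonic case [2, 11] and for exponential interactions [3]. The derivation of the linearized Euler equations for anharmonic chains also uses noise [21]. For deterministic chains, Prosen and Campbell [23] found a divergence at nonzero pressure. It comes from a convective part of the current, which has to be subtracted [4] and which vanishes in our setting.

Closest to the present work are the papers of Prosen [22] and Doyon [7]. They bound transport coefficients from below by means of almost conserved quadratic quantities, and Doyon obtains divergence under assumptions on space-time correlations. We take the quadratic test function from this line of work. Variational bounds on resolvents are also standard for stochastic models [12].

The main obstacle for a deterministic system is that it may have unknown conserved quantities. These could couple to the stress and destroy the sound waves, as the known integrals of the Toda chain do. In general, the linearized Euler equations involve all conserved quantities [8]. We do not classify them. We show that, whatever they are, they do not couple to the stress (Proposition 4.3).

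The mechanism is related to the singular mode $\omega^{-1}$ of [18], where $\omega$ is the phonon frequency. That mode comes from the phonon number, which only the kinetic equation conserves. When $n\ge2$, the angular momentum has the same singularity at long wavelengths, and it is conserved exactly. We exploit this by averaging over many length scales, in the spirit of the Mermin–Wagner theorem [20].

The argument needs a continuous rotation group, and the case $n=1$ remains open. We make no claim about chains driven by heat baths, or about the conductivity in dimension two.

Section 2 sets up the model and Section 3 describes its conservation laws. The results are stated in Section 4, and Section 5 collects estimates on the Gibbs measure. Section 6 deduces the theorems from Proposition 4.3, which is proved in Section 7.

## 2 Crystal vibrations: The Hamiltonian description

### 2.1 The FPU framework

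The lattice is $\mathbb Z^d$, with $d\in\{1,2\}$ and basis $(e_i)$. Throughout the paper $n\ge2$. We write $\nabla_if_x=f_{x+e_i}-f_x$ and define the stretches $r_{x,i}=\nabla_iq_x\in\mathbb R^n$. The index $i$ is dropped when $d=1$. The components of $u\in\mathbb R^n$ are $u^{(1)},\dots,u^{(n)}$.

Let $\mathcal A$ be the algebra of smooth functions of finitely many of the variables $r_{x,i},p_x$ which grow at most polynomially, together with all their derivatives. The variables are treated as independent when we differentiate. The translate of $f\in\mathcal A$ by $x$ is denoted $f_x$, so $f_0=f$. We write $f\simeq f'$ if $f-f'$ is a finite sum of terms $u_x-u$ with $u\in\mathcal A$.

The Hamiltonian is $H=\sum_x\big(\frac12|p_x|^2+\Phi_x\big)$. Let $V$ be a smooth radial function on $\mathbb R^n$ which grows at most polynomially, together with all its derivatives. We assume one of the following.

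**(H1)** $d=1$ and $\Phi=V(r_0)+W(r_0,\dots,r_R)$ for some $R\ge1$. The potential $V$ is the sum of a uniformly convex $C^2$ function and a bounded function. The function $W\in\mathcal A$ is bounded, and invariant under the simultaneous action of $O(n)$ on its arguments.

**(H2)** $d=2$, $\Phi=V(r_{0,1})+V(r_{0,2})$, and $V$ is uniformly convex.

The potential in (1.1) is admissible in both cases. In (H1), $V$ may be any nonconstant polynomial in $|r|^2$ with positive leading coefficient, and $W$ need not be small.

With the stress $\sigma_{x,i}=\sum_y\partial\Phi_y/\partial r_{x,i}$, the equations of motion are

$$
\dot r_{x,i}=\nabla_ip_x,\qquad \dot p_x=\sum_i(\sigma_{x,i}-\sigma_{x-e_i,i}). \tag{2.1}
$$

We denote by $L:\mathcal A\to\mathcal A$ the derivative along (2.1).

### 2.2 Thermal equilibrium

Fix $T>0$. On the torus $(\mathbb Z/N\mathbb Z)^d$, let $\mu_N$ be the probability measure with density proportional to $e^{-H/T}$. For $d=1$ the stretches are unconstrained, which means that the tension is zero. For $d=2$ they range over the gradients of periodic fields $q$. The flow of (2.1) on the torus is global and preserves $\mu_N$.

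By Proposition 5.1 below, the coordinates have moments of all orders, bounded uniformly in $N$. By (2.1) the same holds for their time derivatives, so these stationary processes are tight. We fix any limit point $(r(t),p(t))_{t\in\mathbb R}$. It is a stationary solution of (2.1) on $\mathbb Z^d$, and we call its one-time law $\mu$. For the chain (1.1), $\mu$ is the usual product measure.

The infinite dynamics can also be constructed directly [13]. Our proofs apply to every stationary solution with one-time law $\mu$.

We write $\mathbb E$ for expectation and $\|\cdot\|_m$ for the $L^m$ norm. Stationarity gives $\mathbb E\,Lf=0$, and hence

$$
\mathbb E[f\,Lf']=-\mathbb E[f'\,Lf],\qquad f,f'\in\mathcal A. \tag{2.2}
$$

Constants $C$ may depend on the model, on $T$, and on test functions that have been fixed.

## 3 Conserved quantities

### 3.1 Energy

Let $d=1$. The energy $\mathcal E_x=\frac12|p_x|^2+\Phi_x$ satisfies $L\mathcal E_x=j_{x-1}-j_x$, where

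$$
j_x=-p_{x+1}\cdot\sigma_x-\sum_{y\le x<y'}\frac{\partial\Phi_y}{\partial r_{y'}}\cdot\nabla p_{y'} .
$$

The last sum is absent when $W=0$. The current is linear in the momenta, and

$$
\sum_x\frac{\partial j_x}{\partial p_0}=-\sigma_{-1}+\eta_0-\eta_{-1},\qquad \eta=\sum_{y\le0}|y|\,\frac{\partial\Phi_y}{\partial r_0}. \tag{3.1}
$$

Since $j$ is odd in $p$ and invariant under $O(n)$, it is uncorrelated with stretch, momentum and energy. There is therefore no convective term to subtract. We set

$$
J_N=\sum_{x=1}^Nj_x,\qquad \mathcal C_N(t)=\frac1N\,\mathbb E[J_N(t)J_N(0)],\qquad
\kappa(\lambda)=\liminf_{N\to\infty}\frac1{T^2}\int_0^\infty e^{-\lambda t}\mathcal C_N(t)\,dt .
$$

By Lemma 5.2 below, applied to $j$ and $Lj$, the functions $\mathcal C_N$ are uniformly bounded and uniformly Lipschitz. They thus have limit points $\mathcal C$, and for each of these the left side of (1.3) is at least $\kappa(\lambda)$.

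### 3.2 Angular momentum

For $u,v\in\mathbb R^n$, put $u\wedge v=u^{(1)}v^{(2)}-u^{(2)}v^{(1)}$. The conservation of $\sum_xq_x\wedge p_x$ rests on the following identities:

$$
r_0\wedge\sigma_0=\tau_0-\tau_{-1}\quad(d=1),\qquad\qquad r_{0,i}\wedge\sigma_{0,i}=0\quad(d=2). \tag{3.2}
$$

Here $\tau\in\mathcal A$ can be taken centered.

The second identity holds because $\nabla V(r)$ is parallel to $r$. For the first, let $u^y=r_y\wedge\partial\Phi/\partial r_y$. Rotation invariance gives $\sum_{y=0}^Ru^y=0$. Hence $r_0\wedge\sigma_0=\sum_y\big((u^y)_{-y}-u^y\big)$, and each term of this sum is a discrete gradient.

### 3.3 Formal asymptotic limit

This subsection is heuristic and is not used in the proofs.

If $\sigma$ could be replaced by $c^2r$ in (2.1), long waves would obey (1.4). In dimension one, (1.4) conserves the energy current $-c^2p\cdot r$ of each Fourier mode. Suppose that up to time $t$ the replacement has mean square error $\delta$. A wave with wave number $\xi$ then keeps its current as long as $|\xi|t\sqrt\delta\ll1$. These waves contribute about $\delta^{-1/2}$ to (1.2). It is therefore enough to make $\delta$ tend to zero.

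In a harmonic crystal, the angular momentum is the difference between the numbers of phonons of the two circular polarizations. The mode $\xi$ contributes a fluctuation of size $T/\omega(\xi)\sim|\xi|^{-1}$, which fails to be square integrable exactly when $d\le2$. A slow component of $\sigma-c^2r$ would exert a torque on the long waves at every scale, and the shorter waves could not absorb it. Section 7 makes this argument rigorous, with $\delta$ of order $1/\log t$ when $d=1$.

## 4 Main results

**Theorem 4.1 (Infinite thermal conductivity).** *Assume (H1), with $n\ge2$ and $T>0$. There exist $\kappa_0,\lambda_0>0$ such that*

$$
\kappa(\lambda)\ge\kappa_0\sqrt{\log(1/\lambda)}\qquad\text{for all }0<\lambda<\lambda_0 .
$$

An integration by parts in (1.3) then shows that every limit point $\mathcal C$ of $\mathcal C_N$ satisfies

$$
\limsup_{t\to\infty}\frac1{\sqrt{\log t}}\int_0^t\mathcal C(s)\,ds>0 .
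$$

In particular, $\mathcal C$ is not integrable.

**Theorem 4.2 (Propagation of sound).** *Assume (H1) or (H2), with $n\ge2$ and $T>0$. There exists $c\in(0,\infty)$ with the following property. Let $(G_0,\dots,G_d)$ be a smooth solution on $\mathbb R\times\mathbb R^d$, with compactly supported initial data, of*

$$
\partial_tG_0=\sum_{i=1}^d\partial_iG_i,\qquad \partial_tG_i=c^2\partial_iG_0\quad(1\le i\le d). \tag{4.1}
$$

*Define the fluctuation field*

$$
\mathcal Y^\varepsilon_t=\varepsilon^{d/2}\sum_x\Big[G_0(t,\varepsilon x)\,p_x(t/\varepsilon)+\sum_{i=1}^dG_i(t,\varepsilon x)\,r_{x,i}(t/\varepsilon)\Big].
$$

*Then $\|\mathcal Y^\varepsilon_t-\mathcal Y^\varepsilon_0\|_2\to0$ as $\varepsilon\to0$, locally uniformly in $t$. Under (H1) with $W=0$, the speed of sound is given by $c^2=nT/\mathbb E|r_0|^2$.*

The system (4.1) is the adjoint of (1.4), and its data at time $t$ can be chosen freely. The theorem thus says that the fluctuations at time $t$ are obtained from the initial ones by solving (1.4).

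Both theorems follow from a decomposition of the stress. To state it, let $\partial_y$ be the gradient in the variables $(r_{y,i},p_y)$ of the site $y$. For $f\in\mathcal A$, set

$$
Df=\sum_x\partial_0f_x,\qquad [f]=\sum_y(1+|y|)\,\|\partial_yf\|_8 ,
$$

where $|y|$ is the $\ell^1$ norm. Both sums are finite. Note that $f\simeq f'$ implies $Df=Df'$, and that $\|Df\|_8\le[f]$. We shall see that $\|Df\|_2$ controls the large scale fluctuations of $f$.

**Proposition 4.3.** *Assume (H1) or (H2). There exist $c\in(0,\infty)$ and centered functions $g^k,z^k\in\mathcal A$, $k\ge1$, such that*

$$
\sigma^{(1)}_{0,1}-c^2r^{(1)}_{0,1}=Lg^k+z^k\quad\mu\text{-a.s.},\qquad \lim_{k\to\infty}\|Dz^k\|_4=0. \tag{4.2}
$$

*If $d=1$, the identity holds everywhere, and for some constant $A\ge2$,*

$$
\|Dz^k\|_4\le Ck^{-1/2},\qquad [g^k]+[z^k]\le A^k . \tag{4.3}
$$

This is a form of the Boltzmann–Gibbs principle: up to a small error, $\sigma-c^2r$ is a time derivative. The function $g^k$ is a cubic polynomial, and all the estimates concern the Gibbs measure at a single time.

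## 5 Properties of the Gibbs measure

### 5.1 Integration by parts and the Poincaré inequality

The measures $\mu_N$ and $\mu$ are invariant under translations, under $O(n)$, and under $p\mapsto-p$. For $d=2$ they are also invariant under the symmetries of the square lattice. In particular $r$, $p$ and $\sigma$ are centered. The components of the momenta are independent Gaussians of variance $T$, independent of $r$.

**Proposition 5.1.** *The following statements hold for all $f\in\mathcal A$. They also hold under $\mu_N$ for large $N$, with constants independent of $N$.*

*(i) For every finitely supported $h:\mathbb Z^d\to\mathbb R$,*

$$
\mathbb E\Big[f\sum_{x,i}\nabla_ih(x)\,\sigma_{x,i}\Big]=T\,\mathbb E\sum_{x,i}\nabla_ih(x)\frac{\partial f}{\partial r_{x,i}} . \tag{5.1}
$$

*If $d=1$, then $\nabla h$ may be replaced by any finitely supported function.*

*(ii) For $m=2,4,8,\dots$,*

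$$
\|f-\mathbb Ef\|_m\le C_m\Big(\sum_y\|\partial_yf\|_m^2\Big)^{1/2}. \tag{5.2}
$$

*Proof.* It suffices to work under $\mu_N$. Indeed, (5.2) applied to the coordinates gives uniform moment bounds, and both statements then pass to the limit. Part (i) is an integration by parts in the direction $\nabla h$.

For (ii) with $m=2$, we use three classical facts about the Poincaré inequality $\operatorname{Var}f\le C\,\mathbb E|\nabla f|^2$.

- It holds with $C=\delta^{-1}$ for a density $e^{-U}$ on a Euclidean space with $U''\ge\delta\,\mathrm{Id}$ [5].
- If the density is multiplied by $e^u$ and normalized, the constant grows by a factor of at most $e^{2\|u\|_\infty}$ [10].
- The constant of a product measure is the largest of the constants of its factors.

These facts deal with the momenta, with (H2), and with (H1) when $W=0$.

For general $W$ we use the standard coupling argument for block dynamics; see [6] and [16, Chapters 13 and 14]. Let $\nu$ be the probability measure proportional to $e^{-V/T}dr$. As $W$ is bounded, the law of $R$ consecutive stretches, given any set of the other stretches, dominates $\delta\,\nu^{\otimes R}$ for a fixed $\delta>0$.

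Fix an integer $\ell\ge1+2R^2/\delta$ and let $N>\ell+2R$. Let $P$ be the Markov operator that picks one of the $N$ intervals $B$ of length $\ell$ uniformly, and resamples the stretches in $B$ from their conditional law. Consider two configurations that differ only at $y$, and use the same $B$ for both.

- If $y\in B$, which happens for $\ell$ intervals, the two outcomes can be made equal.
- If $\operatorname{dist}(y,B)>R$, they can be made to differ only at $y$.
- For the remaining $2R$ intervals, sample $B$ in consecutive groups of $R$ sites, starting from the end near $y$. Each group can be made to agree with conditional probability at least $\delta$. Once a group agrees, the conditional laws of the rest of $B$ coincide. The expected number of new disagreements is thus at most $R/\delta$.

The expected Hamming distance after one step is therefore at most $1-(\ell-2R^2/\delta)/N\le1-1/N$. Hence $P$ contracts the Hamming–Lipschitz seminorm of bounded functions by this factor. Since $P$ is self-adjoint and bounded functions are dense in $L^2$, its spectral gap is at least $1/N$. This means that

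$$
\operatorname{Var}f\le\sum_B\mathbb E\operatorname{Var}\big(f\mid r_x,\ x\notin B\big).
$$

Each conditional law is a uniformly bounded perturbation of $\nu^{\otimes\ell}$. This proves (5.2) for $m=2$.

For larger exponents, let $f$ be centered and put $\Gamma^2=\sum_y|\partial_yf|^2$. The Poincaré inequality for $f^m$ and Hölder's inequality give

$$
\|f\|_{2m}^{2m}\le\|f\|_m^{2m}+Cm^2\|f\|_{2m}^{2m-2}\|\Gamma\|_{2m}^2 .
$$

By Young's inequality and induction, $\|f\|_m\le C_m\|\Gamma\|_m$ for every power of two. Finally, $\|\Gamma\|_m^2\le\sum_y\|\partial_yf\|_m^2$. ∎

### 5.2 Linear, quadratic and cubic observables

All kernels below are real and finitely supported, and $|\cdot|_2$ is the $\ell^2$ norm. We write $(a*u)_x=\sum_ya(x-y)u_y$. We shall use

$$
|a(\cdot+v)-a|_2\le|v|\,|\nabla a|_2,\qquad |\nabla a|_2\le C|a|_2. \tag{5.3}
$$

**Lemma 5.2.** *Let $f\in\mathcal A$ be centered. For $m=2,4$,*

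$$
\Big\|\sum_xa(x)f_x\Big\|_m\le C\big(|a|_2\|Df\|_m+|\nabla a|_2[f]\big). \tag{5.4}
$$

*For every finite $m$, the left side is also at most $C_{f,m}|a|_2$.*

*Proof.* We have

$$
\partial_y\sum_xa(x)f_x=a(y)(Df)_y+\sum_v\big(a(y+v)-a(y)\big)\,\partial_yf_{y+v},
$$

and $\|\partial_yf_{y+v}\|_m=\|\partial_{-v}f\|_m$. Both claims follow from (5.2), the triangle inequality in $\ell^2$, and (5.3). ∎

For $d=1$, taking $a$ to be the indicator function of $\{1,\dots,N\}$ gives

$$
\limsup_{N\to\infty}\frac1N\operatorname{Var}\Big(\sum_{x=1}^Nf_x\Big)\le C\|Df\|_2^2 . \tag{5.5}
$$

**Lemma 5.3.** *Let $u$ be a component of $r_{0,i}$ or of $p_0$, and let $f\in\mathcal A$ be centered. For $m=2,4$,*

$$
\big\|D\big((a*u)_0f\big)\big\|_m\le C\big(|a|_2\|Df\|_{2m}+|\nabla a|_2[f]\big)\le C|a|_2[f].
$$

*Proof.* By the product rule,

$$
D\big((a*u)_0f\big)=(\partial_0u)\sum_xa(x)f_x+(a*u)_0\,Df+\sum_x\big((a*u)_x-(a*u)_0\big)\,\partial_0f_x .
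$$

The vector $\partial_0u$ is constant, so (5.4) bounds the first term. For the other two we use Hölder's inequality together with

$$
\|(a*u)_0\|_{2m}\le C|a|_2,\qquad \|(a*u)_x-(a*u)_0\|_{2m}\le C|x|\,|\nabla a|_2 ,
$$

which follow from Lemma 5.2 and (5.3). ∎

The next lemma says that a cubic observable with a small kernel is close to the sum of its three contractions.

**Lemma 5.4.** *Let $u,v,w\in\mathcal A$ be centered and let $f=\sum_{x,y}K(x,y)\,u_xv_yw$. Define*

$$
\gamma_u=\sum_{x,y}K(x,y)\,\mathbb E[v_yw],\qquad \gamma_v=\sum_{x,y}K(x,y)\,\mathbb E[u_xw],\qquad \gamma_w=\sum_{x,y}K(x,y)\,\mathbb E[u_xv_y].
$$

*Then, with a constant that depends on $u,v,w$ but not on $K$,*

$$
\|D(f-\gamma_uu-\gamma_vv-\gamma_ww)\|_4\le C|K|_2 .
$$

*Proof.* Set

$$
B^u=\sum_{x,y}K(x,y)v_{y-x}w_{-x},\qquad B^v=\sum_{x,y}K(x,y)u_{x-y}w_{-y},\qquad B^w=\sum_{x,y}K(x,y)u_xv_y .
$$

These have means $\gamma_u,\gamma_v,\gamma_w$. By the product rule, the function to be estimated equals

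$$
\sum_x\Big[(B^u_x-\gamma_u)\,\partial_0u_x+(B^v_x-\gamma_v)\,\partial_0v_x+(B^w_x-\gamma_w)\,\partial_0w_x\Big].
$$

The number of nonzero terms is bounded independently of $K$. The three forms $B$ are bilinear, with kernels of norm $|K|_2$. It therefore suffices to prove $\|B^w-\gamma_w\|_8\le C|K|_2$, the other two cases being identical. For each site $x'$,

$$
\partial_{x'}B^w=\sum_x\partial_{x'}u_x\sum_yK(x,y)v_y+\sum_y\partial_{x'}v_y\sum_xK(x,y)u_x .
$$

Hölder's inequality and Lemma 5.2 with $m=16$ give

$$
\|\partial_{x'}B^w\|_8\le C\sum_{|x-x'|\le C}\big(|K(x,\cdot)|_2+|K(\cdot,x)|_2\big).
$$

We square, sum over $x'$ and apply (5.2). ∎

## 6 Proof of Theorems 4.1 and 4.2

In this section we assume Proposition 4.3.

### 6.1 A variational bound

**Lemma 6.1.** *For $F,\Psi\in\mathcal A$ with $\|\Psi\|_2\ne0$, and $\lambda>0$,*

$$
\int_0^\infty e^{-\lambda t}\,\mathbb E[F(t)F(0)]\,dt\ \ge\ \frac{(\mathbb E[F\Psi])^2}{\lambda\|\Psi\|_2^2+\lambda^{-1}\|L\Psi\|_2^2}.
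$$

*Proof.* The time shifts form a strongly continuous unitary group on the $L^2$ space of the stationary process. Its generator $\mathcal L$ is skew-adjoint. By (2.1), it agrees with $L$ on functions in $\mathcal A$ evaluated at time zero.

Let $u=(\lambda-\mathcal L)^{-1}F$. The integral equals $\mathbb E[uF]=\lambda\|u\|_2^2$. Moreover $\mathbb E[F\Psi]=\mathbb E[u(\lambda\Psi+L\Psi)]$, and $\mathbb E[\Psi L\Psi]=0$. Hence

$$
(\mathbb E[F\Psi])^2\le\|u\|_2^2\big(\lambda^2\|\Psi\|_2^2+\|L\Psi\|_2^2\big). \qquad ∎
$$

### 6.2 Divergence of the conductivity

*Proof of Theorem 4.1.* Fix $k$, write $g=g^k$ and $z=z^k$, and let $M\ge A^{4k}$. Choose an even $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$, and set

$$
\rho(x)=\chi\Big(\frac{x-1/2}M\Big),\qquad a=\nabla\rho .
$$

Since $\rho(1-x)=\rho(x)$, the kernel $a$ is odd. Moreover

$$
\rho(1)=1,\qquad |\rho|_2^2\le CM,\qquad |a|_2^2\le CM^{-1},\qquad |\nabla a|_2^2\le CM^{-3}.
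$$

Our test function is a multiple of the energy current of the long waves, plus a correction:

$$
\psi=(\rho*r^{(1)})_0\,p^{(1)}_0+(a*r^{(1)})_0\,g .
$$

*Step 1: $\psi$ is almost conserved.* In this step we omit the superscript $(1)$. By (2.1) and a summation by parts,

$$
L\big((\rho*r)_0p_0\big)\simeq(a*p)_0p_0-(a*r)_0\sigma_0 .
$$

By (4.2),

$$
L\big((a*r)_0g\big)=(\nabla a*p)_0\,g+(a*r)_0(\sigma_0-c^2r_0-z).
$$

Since $a$ is odd, $(a*u)_0u_0=\sum_{y>0}a(y)(u_{-y}u_0-u_0u_y)\simeq0$ for $u=p$ and for $u=r$. Adding the two identities, we obtain

$$
L\psi\simeq(\nabla a*p)_0\,g-(a*r)_0\,z .
$$

Lemma 5.3 and (4.3) now give

$$
\|D\psi\|_2^2\le C\Big(M+\frac{A^{2k}}M\Big)\le CM,\qquad
\|DL\psi\|_2^2\le C\Big(\frac1{kM}+\frac{A^{2k}}{M^3}\Big)\le\frac C{kM}. \tag{6.1}
$$

*Step 2: $\psi$ is correlated with the current.* Let $\Psi_N=\sum_{x=1}^N(\psi_x-\mathbb E\psi)$, and let $D^p$ denote the momentum part of $D$. Since $J_N$ is linear in $p$, Gaussian integration by parts gives

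$$
\frac1N\mathbb E[J_N\Psi_N]=\frac TN\sum_y\mathbb E\Big[\frac{\partial J_N}{\partial p_y}\cdot\frac{\partial\Psi_N}{\partial p_y}\Big]\ \longrightarrow\ T\,\mathbb E[D^pj\cdot D^p\psi]
$$

as $N\to\infty$. The vector $D^pj$ is given by (3.1), and

$$
D^p\psi=(\rho*r^{(1)})_0\,(1,0,\dots,0)+\sum_x(a*r^{(1)})_x\frac{\partial g_x}{\partial p_0}.
$$

The last sum has $L^2$ norm at most $C|a|_2[g]\le CA^{-k}$. By Proposition 5.1(i) and translation invariance,

$$
\mathbb E\big[\sigma^{(1)}_{-1}(\rho*r^{(1)})_0\big]=T\rho(1)=T,
$$

$$
\mathbb E\big[(\eta_0-\eta_{-1})(\rho*r^{(1)})_0\big]=-\mathbb E\big[\eta_0\,(a*r^{(1)})_0\big]=O(M^{-1/2}).
$$

Therefore

$$
\lim_{N\to\infty}\frac1N\mathbb E[J_N\Psi_N]=-T^2+O(A^{-k}). \tag{6.2}
$$

*Step 3: choice of the parameters.* Apply Lemma 6.1 to $J_N$ and $\Psi_N$, divide by $N$, and let $N\to\infty$. By (5.5), (6.1) and (6.2), for all large $k$ and all $M\ge A^{4k}$,

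$$
\kappa(\lambda)\ge\frac1C\Big(\lambda M+\frac1{\lambda kM}\Big)^{-1}.
$$

For small $\lambda$, take

$$
k=\Big\lfloor\frac{\log(1/\lambda)}{5\log A}\Big\rfloor,\qquad M=\frac1{\lambda\sqrt k}.
$$

Then $M\ge A^{5k}/\sqrt k\ge A^{4k}$, and we obtain $\kappa(\lambda)\ge\sqrt k/(2C)$. ∎

### 6.3 The wave equation

*Proof of Theorem 4.2.* By symmetry it suffices to treat the first component of $\mathcal Y^\varepsilon$, and we again omit the superscript. Exchanging the lattice axes if $d=2$, we get from (4.2) decompositions

$$
\sigma_{0,i}-c^2r_{0,i}=Lg^{k,i}+z^{k,i},\qquad 1\le i\le d,
$$

with the same constant $c$. Put

$$
a_i(t,x)=\varepsilon^{d/2-1}\big(G_0(t,\varepsilon x+\varepsilon e_i)-G_0(t,\varepsilon x)\big).
$$

On bounded time intervals, $|a_i|_2+|\partial_ta_i|_2\le C$ and $|\nabla a_i|_2\le C\varepsilon$.

We differentiate $\mathcal Y^\varepsilon_t$ using (2.1), and sum by parts. By (4.1) and Taylor's formula,

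$$
\frac d{dt}\mathcal Y^\varepsilon_t=-\sum_{x,i}a_i(t,x)\,\big(Lg^{k,i}_x+z^{k,i}_x\big)(t/\varepsilon)+\mathcal R^\varepsilon_t .
$$

Here $\mathcal R_t^\varepsilon$ is linear in $r$ and $p$, with coefficients of $\ell^2$ norm $O(\varepsilon)$. By Lemma 5.2, $\|\mathcal R^\varepsilon_t\|_2\le C\varepsilon$.

Since $(Lg_x)(t/\varepsilon)=\varepsilon\frac d{dt}[g_x(t/\varepsilon)]$, we can integrate the terms containing $Lg^{k,i}$ by parts in time. By Lemma 5.2, their time integral has $L^2$ norm at most $C_k\varepsilon$. The terms containing $z^{k,i}$ are bounded by (5.4). Altogether,

$$
\|\mathcal Y^\varepsilon_t-\mathcal Y^\varepsilon_0\|_2\le C_k\,\varepsilon+C\|Dz^k\|_2
$$

on bounded time intervals, with $C$ independent of $k$. We let $\varepsilon\to0$ and then $k\to\infty$. The value of $c$ is computed in Section 7.3. ∎

## 7 Proof of Proposition 4.3

We multiply a local angular momentum by a weighted sum of the stretches. The time derivative of this product is a cubic observable, and one of its contractions is the stress. Averaging over scales leaves this contraction unchanged and makes the kernel small.

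### 7.1 Local angular momentum

For an integer $\ell\ge2$, let $\Lambda_\ell=\{0,\dots,\ell-1\}^d$ and $\varphi_\ell=\ell^{-d}\mathbf 1_{\Lambda_\ell}$. In this subsection a bar denotes convolution with $\varphi_\ell$.

The position relative to the local mean, $Q=q_0-\bar q_0$, is a function of the stretches. To write it as such, choose for each $y\in\Lambda_\ell$ a shortest lattice path from $-y$ to $0$ that stays within distance $2$ of the straight segment. Sum the stretches along the path and average over $y$. This gives

$$
Q=\sum_i(\theta_{\ell,i}*r_{\cdot,i})_0,\qquad 0\le\theta_{\ell,i}(x)\le C(1+|x|)^{1-d}\,\mathbf 1_{\Lambda_\ell}(x). \tag{7.1}
$$

Indeed, $\theta_{\ell,i}(x)$ is the fraction of the paths that use the bond from $-x$ to $-x+e_i$. When $d=2$, using this bond confines $y$ to a cone of angle $C/(1+|x|)$.

We have

$$
LQ=p_0-\bar p_0,\qquad \nabla_iQ=r_{0,i}-\bar r_{0,i}. \tag{7.2}
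$$

For $d=2$, the second identity uses that $r$ is a gradient field, which holds almost surely. The identities below are accordingly understood almost surely if $d=2$, and everywhere if $d=1$.

Given a kernel $b$, define

$$
X=(b*r^{(2)}_{\cdot,1})_0,\qquad S(b,\ell)=X\;Q\wedge p_0 .
$$

**Lemma 7.1.** *Let $Y^i=(\nabla_iX)\,Q_{e_i}-X\bar r_{0,i}$. Then*

$$
LS(b,\ell)\simeq(LX)\,Q\wedge p_0-X\,\bar p_0\wedge p_0-\sum_iY^i\wedge\sigma_{0,i}+(\nabla X)\,\tau, \tag{7.3}
$$

*where the last term is present only if $d=1$. Moreover,*

$$
(\mathbb EY^i)\wedge\sigma_{0,i}=\mathbb E\big[Xr^{(2)}_{0,i}\big]\,\sigma^{(1)}_{0,i}. \tag{7.4}
$$

*Proof.* By (2.1), (7.2) and a summation by parts,

$$
LS(b,\ell)\simeq(LX)\,Q\wedge p_0+X(p_0-\bar p_0)\wedge p_0-\sum_i\nabla_i(XQ)\wedge\sigma_{0,i}.
$$

Here $p_0\wedge p_0=0$, and (7.2) gives

$$
\nabla_i(XQ)=Y^i+Xr_{0,i}. \tag{7.5}
$$

We now use (3.2). The term $-X\sum_ir_{0,i}\wedge\sigma_{0,i}$ vanishes if $d=2$. If $d=1$, it equals $-X(\tau_0-\tau_{-1})\simeq(\nabla X)\tau$. This proves (7.3).

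The left side of (7.5) has mean zero, so $\mathbb EY^i=-\mathbb E[Xr_{0,i}]$. By reflection symmetry in $\mathbb R^n$, only the second component of this vector can be nonzero. This gives (7.4). ∎

Note that $LX=(\nabla_1b*p^{(2)})_0$. The first three terms on the right of (7.3) are therefore sums of a bounded number of cubic observables of the form treated in Lemma 5.4. In each of them, $u$ and $v$ are coordinates, and $w$ is a component of $p_0$ or of $\sigma_{0,i}$. Up to signs, reflections and unit shifts, which do not depend on $b$ or $\ell$, the kernels are

$$
\nabla_ib(x)\,\theta_{\ell,i'}(y)\qquad\text{and}\qquad b(x)\,\varphi_\ell(y). \tag{7.6}
$$

We next identify their contractions. Each cubic term has two factors with superscript $(2)$ and one with superscript $(1)$, and it contains an even number of momenta. The product of two factors has mean zero unless they carry the same superscript and contain an even number of momenta. In a nonzero contraction, the remaining factor is thus $r^{(1)}_{0,i}$ or $\sigma^{(1)}_{0,i}$. The contractions of the second kind are given by (7.4). The sum of all the contractions is therefore

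$$
-\sum_i\mathbb E\big[Xr^{(2)}_{0,i}\big]\,\sigma^{(1)}_{0,i}+\text{a linear combination of the }r^{(1)}_{0,i}. \tag{7.7}
$$

### 7.2 Averaging over scales

Let $b_\ell(x)=\prod_i(1-|x_i|/\ell)_+$, and set

$$
\alpha_\ell=\mathbb E\big[(b_\ell*r^{(2)}_{\cdot,1})_0\;r^{(2)}_{0,1}\big]=\ell^{-d}\,\Big\|\sum_{x\in\Lambda_\ell}r^{(2)}_{x,1}\Big\|_2^2 .
$$

**Lemma 7.2.** *We have $\inf_\ell\alpha_\ell>0$.*

*Proof.* Choose $h$ equal to $x_1$ on $\{0,\dots,\ell\}^d$, with $|\nabla h|\le C$ and with support of diameter at most $C\ell$. By (5.1),

$$
\mathbb E\Big[\sum_{x\in\Lambda_\ell}r^{(2)}_{x,1}\ \sum_{y,i}\nabla_ih(y)\,\sigma^{(2)}_{y,i}\Big]=T\ell^d .
$$

By Lemma 5.2, the second factor has $L^2$ norm at most $C\ell^{d/2}$. The claim follows from the Cauchy–Schwarz inequality. ∎

We now define

$$
S^k=\frac1k\sum_{\ell\in\{2,4,\dots,2^k\}}\frac1{\alpha_\ell}\,S(b_\ell,\ell'),\qquad
\ell'=\begin{cases}\ell&\text{if }d=1,\\ 2^k&\text{if }d=2,\end{cases}
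$$

and we put $b^k=k^{-1}\sum_\ell b_\ell/\alpha_\ell$. Summing (7.3) with the same weights gives a formula for $LS^k$. In it, the coefficient of $\sigma^{(1)}_{0,1}$ among the contractions (7.7) is exactly $-1$. Let $K^k$ denote any one of the kernels (7.6), summed with these weights.

*The case $d=1$.* By (7.1) and Lemma 7.2, the contribution of the scale $\ell$ to $K^k$ is bounded by $C/(k\ell)$ and is supported in $|x|+|y|\le2\ell$. Hence

$$
|K^k(x,y)|\le\frac{C\,\mathbf 1_{\{|x|+|y|\le2^{k+1}\}}}{k\,(1+|x|+|y|)},\qquad\text{so that}\qquad |K^k|_2^2\le\frac Ck .
$$

The last term of (7.3) sums to $(\nabla b^k*r^{(2)})_0\,\tau$. By Lemma 5.3,

$$
\big\|D\big((\nabla b^k*r^{(2)})_0\,\tau\big)\big\|_4\le C|\nabla b^k|_2\le\frac Ck\sum_\ell\ell^{-1/2}\le\frac Ck .
$$

Set $g^k=-S^k$. Lemma 5.4 now yields a number $\gamma_k$ and a function $\zeta^k\in\mathcal A$ such that

$$
\sigma^{(1)}_{0,1}-\gamma_k\,r^{(1)}_{0,1}=Lg^k+\zeta^k, \tag{7.8}
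$$

with $\|D\zeta^k\|_4\le Ck^{-1/2}$. The terms hidden in $\simeq$ have been included in $\zeta^k$; they do not affect $D\zeta^k$.

*The case $d=2$.* The kernels are now $\nabla_ib^k(x)\,\theta_{2^k,i'}(y)$ and $b^k(x)\,\varphi_{2^k}(y)$. The function $\nabla b^k$ is supported in $|x|\le2^{k+1}$ and is bounded by $C/(k(1+|x|))$. Together with (7.1), this gives

$$
|\nabla b^k|_2^2\le\frac Ck,\qquad |\theta_{2^k,i'}|_2^2\le Ck .
$$

Also $|b^k|_2\le C2^k/k$ and $|\varphi_{2^k}|_2=2^{-k}$. Thus

$$
|K^k|_2\le C,\qquad \sup|K^k|\le C/k .
$$

The finite family of kernels therefore tends weakly to zero in $\ell^2$. By Mazur's lemma, there is a sequence of finite convex combinations of the $S^k$ along which all the kernels tend to zero in norm. The coefficient of $\sigma^{(1)}_{0,1}$ remains $-1$. Lemma 5.4 then gives (7.8) with $\|D\zeta^k\|_4\to0$, except for additional multiples of $\sigma^{(1)}_{0,2}$ and $r^{(1)}_{0,2}$.

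To remove these, we average the identity with its image under the lattice reflection $x_2\mapsto-x_2$. This reflection commutes with $L$, preserves $\mu$, and preserves the $L^4$ norm of each component of $D\zeta^k$. It fixes $r_{0,1}$ and $\sigma_{0,1}$. It sends $r_{0,2}$ to $-r_{-e_2,2}\simeq-r_{0,2}$, and acts in the same way on $\sigma_{0,2}$. So (7.8) holds for $d=2$ as well.

In both dimensions $g^k$ is odd in $p$, hence centered. Taking expectations in (7.8) shows that $\zeta^k$ is centered too.

### 7.3 The speed of sound

It remains to replace $\gamma_k$ by a positive constant. Fix a nonzero function in $C_c^\infty(\mathbb R^d)$. Let $h_\varepsilon(x)$ be its value at $\varepsilon x$, multiplied by the constant that makes $\sum_i|\nabla_ih_\varepsilon|_2^2=1$. The second differences of $h_\varepsilon$ then have $\ell^2$ norm $O(\varepsilon)$. Put

$$
F_\varepsilon=\sum_{x,i}\nabla_ih_\varepsilon(x)\,r^{(1)}_{x,i},\qquad v_\varepsilon=\|F_\varepsilon\|_2^2 .
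$$

By (5.1),

$$
\mathbb E\Big[F_\varepsilon\sum_{x,i}\nabla_ih_\varepsilon(x)\,\sigma^{(1)}_{x,i}\Big]=T .
$$

With Lemma 5.2, this gives $C^{-1}\le v_\varepsilon\le C$. A summation by parts also gives $\|LF_\varepsilon\|_2\le C\varepsilon$.

Take the identity (7.8) for the direction $i$, obtained by exchanging the axes if $i=2$. Translate it to $x$, multiply by $\nabla_ih_\varepsilon(x)F_\varepsilon$, sum over $x$ and $i$, and take expectations. By (2.2), the terms containing $Lg^k$ contribute at most $C_k\varepsilon$. The terms containing $\zeta^k$ are bounded by (5.4). Hence

$$
|T-\gamma_kv_\varepsilon|\le C\|D\zeta^k\|_2+C_k\,\varepsilon .
$$

Let $v$ be a limit point of $v_\varepsilon$ as $\varepsilon\to0$, and define $c^2=T/v\in(0,\infty)$. Then $|\gamma_k-c^2|\le C\|D\zeta^k\|_2$. The function

$$
z^k=\zeta^k+(\gamma_k-c^2)\,r^{(1)}_{0,1}
$$

is centered and satisfies (4.2). When $d=1$ it also satisfies the first bound in (4.3).

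If $d=1$ and $W=0$, the stretches are independent, so $v_\varepsilon=\mathbb E|r_0|^2/n$. This gives the value of $c$ stated in Theorem 4.2.

Finally, let $d=1$. The function $g^k$ is a sum of at most $C4^k$ cubic monomials with bounded coefficients, in variables at distance at most $2^k$ from the origin. Applying $L$ to such a monomial replaces one coordinate at a time by a difference of momenta or of stresses. Since $z^k=\sigma^{(1)}_0-c^2r^{(1)}_0-Lg^k$ everywhere, we obtain $[g^k]+[z^k]\le C8^k$. This is at most $A^k$ for a suitable $A\ge2$, and Proposition 4.3 is proved. ∎
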